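\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Lifting Galois representations to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\C{\text{\bf C}}
\def\F{\text{\bf F}}
\def\wt{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

Does every mod $p$ representation of the absolute Galois group of a field
come from a representation in characteristic zero? Khare and Serre asked
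for the first step, a lift modulo $p^2$, having shown that it exists in
dimension 2 \cite{Khare}, \cite[Question 1.1]{KL}. Merkurjev and Scavia
found that this step can fail from dimension 3 on \cite{MS, MSlifting}.
That does not decide the question in characteristic zero, because a
representation with no lift to $\Z/p^2$ may still lift to a ramified
extension of $\Z_p$. We show that lifts to characteristic zero need not
exist, however much ramification is allowed in the coefficients or in the
representation.

For the fields of number theory, the answer is positive. Emerton and Gee
constructed lifts over $p$-adic fields \cite{EG}, and Luo treats all local
fields \cite{Luo}. Over global fields, Scavia has found representations
with no lift modulo $p^2$ \cite{Scavia}, and yet a recent preprint shows
that lifts to characteristic zero always exist \cite{global}. Our main
result is that this stops at global fields. Every finitely generated field
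of characteristic not $p$ which is neither finite nor global, such as
$\Q(t)$, has a 3-dimensional representation over $\F_{p^2}$ with no lift to
characteristic zero (Theorem \ref{arithmetic}). This holds for every prime
$p$. After a finite extension of the field, the image can be all of
$GL_3(\F_{p^2})$ (Corollary \ref{onto}).

That proof uses the action of the Galois group on roots of unity. There are
also counterexamples over fields which contain $\C$, for other reasons.
Over a function field of dimension at least 3 over an algebraically closed
field, the rings to which a representation lifts can be cut out by any
given system of polynomial equations (Theorem \ref{murphy}). For example,
there is a representation of the Galois group of $\C(x,y,z)$ that lifts to
no ring in which $p\neq 0$. The dimensions there grow with $p$. Our last
result is uniform: for every odd prime $p$, every $n\geq 27$, and every
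base field of characteristic not $p$, the generic representation onto
$GL_n(\F_p)$ has no lift to characteristic zero (Theorem \ref{uniform}).
The obstruction is an unramified Brauer class of the kind discovered by
Saltman \cite{Saltman}. A lift would force this class to be negligible in
Serre's sense, which is ruled out by the description of negligible classes
in terms of transfers \cite{MS, Totaro}.

Several earlier constructions are close to ours. Florence gave a
3-dimensional flag of representations over $\Q((t))$ that does not lift, as
a flag, modulo $p^2$; see \cite[section 1.2]{MSlifting} and
\cite{Florence}. De Clercq found triples of commuting matrices with no
commuting lifts modulo $p^2$ \cite{DC}. Jelisiejew constructed finite
schemes in characteristic $p$ with no lift to characteristic zero
\cite{Jelisiejew}. Such a scheme gives a tuple of commuting matrices, and
so one can deduce from his theorem that there is some non-liftable
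representation over $\C(t_1,\ldots,t_r)$ for $r$ large. That deduction
gives no bound on the dimension independent of $p$, and it does not reach
$\Q(t)$ or $\C(x,y,z)$.

Two cases are not decided here: representations of dimension 2, and
function fields of surfaces over an algebraically closed field (Questions
\ref{ranktwo} and \ref{surfaces}).

\section{Definitions}
\label{definitions}

Fix a prime number $p$, and let $k$ be a finite field of characteristic
$p$. Write $\Gamma_K$ for the absolute Galois group of a field $K$.
Homomorphisms of profinite groups are always continuous.

\begin{definition}
A {\it coefficient ring} is a complete noetherian local ring $A$ with
finite residue field $k_A$, together with an embedding of $k$ in $k_A$. A
{\it lift} to $A$ of a representation $\rho\colon\Gamma\to GL_n(k)$ is a
homomorphism $\Gamma\to GL_n(A)$ whose reduction is $\rho\otimes_k k_A$. We
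say that $\rho$ {\it lifts to characteristic zero} if it lifts to the ring
of integers $O$ of some finite extension of $\Q_p$.
\end{definition}

It is equivalent to ask for a lift to a coefficient ring in which $p$ is
not nilpotent, since such a ring maps to some $O$. We write $\pi$ for a
uniformizer of $O$. If $K$ has characteristic $p$, then $\Gamma_K$ has
$p$-cohomological dimension at most 1 and all its representations lift
\cite[section II.2.2]{Serre}. So that case will be excluded.

We need the structure of the Galois group of a henselian field
\cite[sections 5.2 and 5.3]{EP}. Let $v$ be a valuation on $K$ whose value
group is isomorphic to $\Z^r$ and whose residue field $\kappa$ has
characteristic not $p$. Let $L$ be the henselization. Let $\Pi$ be the
kernel of the map from the inertia subgroup of $\Gamma_L$ to its maximal
pro-$p$ quotient. Then $\Pi$ has order prime to $p$, and there is an exact
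sequence
$$1\to \Z_p(1)^r\to \Gamma_L/\Pi\to \Gamma_{\kappa}\to 1,$$
in which $\Gamma_{\kappa}$ acts on the kernel by the cyclotomic character.
Let $t_1,\ldots,t_r$ be elements of $K^*$ whose values form a basis of the
value group. If $\kappa$ contains $\mu_m$ for a power $m$ of $p$, then the
Kummer characters $\Gamma_L\to\mu_m$ of the $t_i$ restrict to a basis for
the homomorphisms $\Z_p(1)^r\to\mu_m$. If $\kappa$ contains all the
$p$-power roots of unity, then the $p$-adic Kummer characters give an
isomorphism
\begin{equation}
\label{product}
\Gamma_L/\Pi\cong \Z_p^r\times\Gamma_{\kappa}.
\end{equation}
For example, $\kappa(t_1,\ldots,t_r)$ has such a valuation, given by the
lexicographic order of vanishing.

\begin{lemma}
\label{tame}
If $\rho\colon\Gamma_L\to GL_n(k)$ is trivial on $\Pi$, then so is every
lift of $\rho$.
\end{lemma}

\begin{proof}
A lift takes $\Pi$ into the kernel of $GL_n(A)\to GL_n(k_A)$, which is a
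pro-$p$ group.
\end{proof}

Let $G$ be a finite group, and let $U$ be a faithful representation of $G$
over a field $F$. The extension $F(U)/F(U)^G$ gives a surjection
$\Gamma_{F(U)^G}\to G$. For $G=GL_n(k)$, we call this a {\it generic
representation} over $F$.

\begin{lemma}
\label{generic}
Let $F$ be an algebraically closed field of characteristic not $p$. If a
generic representation onto $GL_n(k)$ over $F$ lifts to $A$, then so does
every representation $\rho\colon\Gamma_K\to GL_n(k)$ with $K$ containing
$F$.
\end{lemma}

\begin{proof}
Let $T$ be the $G$-torsor over $K$ given by $\rho$. By Hilbert's Theorem
90, $(T\times U)/G$ is an affine space over $K$, and it dominates $U/G$. So
its function field $K(t_1,\ldots,t_r)$ contains $F(U)^G$, and the generic
representation and $\rho$ become conjugate over that field. Thus $\rho$
lifts to $A$ over $K(t_1,\ldots,t_r)$. By Lemma \ref{tame} and
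(\ref{product}), this lift gives a representation of
$\Z_p^r\times\Gamma_K$. Its restriction to $\Gamma_K$ lifts $\rho$.
\end{proof}

A representation of $\Z_p^r$ is given by $r$ commuting operators, and so we
will also be lifting modules. Let $M$ be a finite-dimensional
$k[X_1,\ldots,X_r]$-module. A {\it lift} of $M$ is an
$A[X_1,\ldots,X_r]$-module $\wt{M}$, free of finite rank over $A$, with an
isomorphism $\wt{M}\otimes_A k_A\cong M\otimes_k k_A$. The endomorphisms of
$M$ that lift to endomorphisms of the module $\wt{M}$ form a
$k$-subalgebra.

\begin{lemma}
\label{idempotent}
Let $\wt{M}$ be a lift of $M=\oplus_i M_i$, and suppose that the
projections to the summands lift to endomorphisms of $\wt{M}$. Then
$\wt{M}=\oplus_i\wt{M}_i$, with $\wt{M}_i$ a lift of $M_i$. Any
homomorphism $M_i\to M_j$ that lifts to an endomorphism of $\wt{M}$ lifts
to a homomorphism $\wt{M}_i\to\wt{M}_j$.
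\end{lemma}

\begin{proof}
The endomorphism ring of $\wt{M}$ is finite over the complete local ring
$A$. So orthogonal idempotents with sum 1 in any quotient of that ring lift
to orthogonal idempotents $\epsilon_i$ with sum 1. Let
$\wt{M}_i=\epsilon_i\wt{M}$. If $f$ lifts a homomorphism $M_i\to M_j$, then
so does $\epsilon_jf\epsilon_i$.
\end{proof}

\section{Finitely generated fields}

We now give the 3-dimensional counterexamples. The method is a
two-variable form of Grothendieck's proof of the monodromy theorem
\cite[Appendix]{ST}. With two commuting inertia elements, his argument
constrains the pair so strongly that the constraint is visible modulo $p$.

\begin{theorem}
\label{arithmetic}
Let $K$ be a finitely generated field of characteristic not $p$ which is
neither finite nor global. Let $k$ be a finite field of characteristic $p$
other than $\F_p$, and let $n\geq 3$. Then there is a representation
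$\Gamma_K\to GL_n(k)$ that does not lift to characteristic zero.
\end{theorem}

The proof comes down to a statement about three matrices. Let $N$ in
$M_n(k)$ be a nilpotent Jordan block of size $n$, and fix an element $a$ of
$k-\F_p$. A matrix over $O$ with unipotent reduction generates a pro-$p$
group, and so it can be raised to any power in $\Z_p$.

\begin{lemma}
\label{matrices}
Let $n\geq 3$, and let $q$ be an element of $\Z_p^*$ which is not a root of
unity. There are no matrices $g,h,s$ in $GL_n(O)$ such that $g$ reduces to
$1+N$, $h$ reduces to $1+aN$, and
$$gh=hg,\qquad sgs^{-1}=g^q,\qquad shs^{-1}=h^q.$$
\end{lemma}

\begin{proof}
Suppose that there are. Enlarge $O$ so that it contains the eigenvalues of
$g$ and $h$. They lie in $1+\pi O$. The eigenvalues of each matrix are
permuted by $\lambda\mapsto\lambda^q$, and so each one satisfies
$\lambda^{q^j-1}=1$ for some $j\geq 1$. Since $q^j-1\neq 0$, they are
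$p$-power roots of unity.

The matrix $1+N$ has a cyclic vector, and hence so does $g$, by Nakayama's
lemma. Therefore $h=f(g)$ for a unique polynomial
$$f(T)=\sum_{i=0}^{n-1}b_i(T-1)^i$$
over $O$, and $b_1$ reduces to $a$.

We first show that $g$ has only one eigenvalue. Suppose that
$\lambda\neq\lambda'$ are eigenvalues of $g$. Then $\mu=f(\lambda)$ and
$\mu'=f(\lambda')$ are eigenvalues of $h$. Let $\zeta=\lambda/\lambda'$ and
$\xi=\mu/\mu'$. Since $\lambda$ and $\lambda'$ are congruent to 1, we have
$$\frac{\xi-1}{\zeta-1}=\frac{\lambda'}{\mu'}\cdot
\frac{f(\lambda)-f(\lambda')}{\lambda-\lambda'}\equiv b_1\pmod{\pi}.$$
In particular, $\xi-1$ and $\zeta-1$ have the same valuation. So the
$p$-power roots of unity $\xi$ and $\zeta$ have the same order, and
$\xi=\zeta^c$ for a positive integer $c$. But then the left side is
$1+\zeta+\cdots+\zeta^{c-1}\equiv c$. This is impossible, because $a$ is
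not in $\F_p$.

Let $\lambda$ be the eigenvalue of $g$. Then $\mu=f(\lambda)$ is the only
eigenvalue of $h$, and $\lambda^q=\lambda$ and $\mu^q=\mu$. Replacing $g$
by $g/\lambda$ and $h$ by $h/\mu$, we can assume that both are unipotent.
So $g=1+X$ with $X^n=0$ and $X^{n-1}\neq 0$, and
$$h=1+b_1X+b_2X^2+\cdots,$$
where $b_1$ reduces to $a$ and $b_2$ reduces to 0. Over the fraction field
of $O$, we can write
$$\log h=\sum_{i=1}^{n-1}d_i(\log g)^i,$$
and these powers of $\log g$ are linearly independent. Conjugation by $s$
multiplies both logarithms by $q$. So $d_i(q^i-q)=0$, which gives that
$d_i=0$ for $i\geq 2$. That is, $h=\sum_i\binom{d_1}{i}X^i$. Since
$n\geq 3$, we can compare coefficients of $X$ and $X^2$ to get
$$2b_2=b_1(b_1-1).$$
The left side reduces to 0 and the right side to $a(a-1)\neq 0$, a
contradiction.
\end{proof}

\begin{proof}
(Theorem \ref{arithmetic})
Let $m$ be a power of $p$ with $m\geq n$, so that $1+N$ and $1+aN$ have
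order dividing $m$. By our assumption, $K$ is a finite extension of $F(t)$
for an infinite finitely generated field $F$. Choose a closed point of the
affine line over $F$ whose residue field contains $\mu_m$, and extend the
corresponding valuation to a discrete valuation $v_1$ on $K$. Its residue
field is infinite and finitely generated, and so it has a discrete
valuation whose residue field $\kappa$ is finitely generated of
characteristic not $p$. Composing the two, we get a valuation on the
completion $K_1$ of $K$ at $v_1$, with value group $\Z^2$ and residue field
$\kappa$. Let $L$ be the henselization of $K_1$ for this valuation.

We claim that the restriction $H^1(K,\Z/m)\to H^1(K_1,\Z/m)$ is surjective.
The field $K_1$ contains $\mu_m$, and so $v_1$ splits completely in
$K'=K(\mu_m)$. By Kummer theory and weak approximation, $H^1(K',\Z/m)$ maps
onto the product of the groups $H^1(K_1,\Z/m)$ over the valuations above
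$v_1$. For $\chi$ in $H^1(K',\Z/m)$, the transfer of $\chi$ to $K$
restricts on $K_1$ to the sum of these components of $\chi$. That proves
the claim.

Apply the claim to the Kummer characters of two elements of $K_1$ whose
values generate $\Z^2$. We obtain homomorphisms
$\chi_1,\chi_2\colon\Gamma_K\to\Z/m$ and a basis $\tau_1,\tau_2$ for
$\Z_p(1)^2\subset\Gamma_L/\Pi$ such that $\chi_i(\tau_j)=\delta_{ij}$.
Define
$$\rho(\gamma)=(1+N)^{\chi_1(\gamma)}(1+aN)^{\chi_2(\gamma)}.$$

Suppose that the restriction of $\rho$ to $\Gamma_L$ has a lift $\wt{\rho}$
to $O$. By Lemma \ref{tame}, it factors through $\Gamma_L/\Pi$. Since
$\kappa$ is finitely generated, its cyclotomic character has infinite
image. So there is an element $\sigma$ of $\Gamma_L/\Pi$ that acts on
$\Z_p(1)^2$ by a scalar $q$ which is not a root of unity. Then the matrices
$\wt{\rho}(\tau_1)$, $\wt{\rho}(\tau_2)$, and $\wt{\rho}(\sigma)$
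contradict Lemma \ref{matrices}.
\end{proof}

The representation just constructed is unipotent. Because the obstruction
is local, we can also make it absolutely irreducible.

\begin{corollary}
\label{onto}
Under the assumptions of Theorem \ref{arithmetic}, there is a finite
separable extension $K'$ of $K$ and a surjective representation
$\Gamma_{K'}\to GL_n(k)$ that does not lift to characteristic zero.
\end{corollary}

\begin{proof}
Keep the notation of the previous proof, and embed $G=GL_n(k)$ in a
symmetric group $S_d$. Then $\Gamma_{K_1}$ acts through $\rho$ on
$\{1,\ldots,d\}$, and this is the action on the roots of some monic
separable polynomial $f_1$ over $K_1$. Let $v_2$ be a discrete valuation on
$K$ above a different closed point of the affine line. Its residue field
has an $S_d$-extension, by Hilbert's irreducibility theorem. So there is a
monic polynomial $f_2$ of degree $d$ with Galois group $S_d$ over the
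completion of $K$ at $v_2$.

Choose a monic polynomial over $K$ which is close to $f_1$ at $v_1$ and
close to $f_2$ at $v_2$. By Krasner's lemma, after numbering its roots
suitably, we get a surjection $\Gamma_K\to S_d$ that agrees with $\rho$ on
$\Gamma_{K_1}$. Let $\Gamma_{K'}$ be the inverse image of $G$. It contains
the image of $\Gamma_L$, and we showed that $\rho$ has no lift on
$\Gamma_L$.
\end{proof}

\begin{remark}
If $p+1$ is invertible in $K$, there is also a 6-dimensional counterexample
over $\F_p$. Take $n=3$ and $k=\F_{p^2}$, and choose $v_1$ so that its
residue field also contains $\mu_{p+1}$. The claim above, with $p+1$ in
place of $m$, gives a character $\theta\colon\Gamma_K\to k^*$ of order
$p+1$ which is totally ramified at $v_1$. View $\rho\otimes\theta$ as a
representation over $\F_p$. After extending scalars to $k$, it is the sum
of two pieces, on which $\Pi$ acts by the distinct characters $\theta$ and
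$\theta^{-1}$. Since $\Pi$ has order prime to $p$, any lift to a ring $O$
with $k\subset k_O$ splits in the same way on $\Gamma_L$. Twisting the
first summand by the Teichm\"uller lift of $\theta^{-1}$ would give a lift
of $\rho$ on $\Gamma_L$.
\end{remark}

\begin{remark}
The positive results for local fields do not extend to higher local fields.
For a prime $l\equiv 1\pmod{m}$, the field $\Q_l((t))$ can play the role of
$L$ in the proof of Theorem \ref{arithmetic}, with $\chi_1$ and $\chi_2$
the Kummer characters of $t$ and $l$.
\end{remark}

Characters lift by Teichm\"uller representatives. That leaves one
dimension.

\begin{question}
\label{ranktwo}
Does every representation $\Gamma_K\to GL_2(k)$ lift to characteristic
zero, for every field $K$? Here, as always, the lift is only required to be
continuous.
\end{question}

\section{Function fields of dimension at least 3}

Lemma \ref{matrices} says nothing about fields that contain all roots of
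unity. We now use a different source of rigidity: by (\ref{product}), the
inertia group commutes with the Galois group of the residue field. As a
result, lifting a Galois representation can mean lifting a whole diagram of
modules. The theorem is an instance of Murphy's law in Vakil's sense
\cite{Vakil, Jelisiejew}.

\begin{theorem}
\label{murphy}
Let $K$ be the function field of a variety of dimension at least 3 over an
algebraically closed field $F$ of characteristic not $p$. Let $B$ be a
finitely generated commutative ring with a homomorphism
$\varphi\colon B\to k$. Then there is a representation
$\rho\colon\Gamma_K\to GL_n(k)$, for some $n$, with the following property.
For every coefficient ring $A$, $\rho$ lifts to $A$ if and only if
$\varphi$ lifts to a homomorphism $B\to A$.
\end{theorem}

\begin{example}
For $B=\Z/p^m$, we get a representation over $\F_p$ that lifts to $\Z/p^m$
but not to any ring in which $p^m\neq 0$. For $B=\Z[T]/(T^e-p)$, we get one
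that lifts to $O$ exactly when $O$ contains an $e$th root of $p$. So even
when a lift to characteristic zero exists, there is no bound on the
ramification of the coefficients that it needs.
\end{example}

\begin{proof}
(Theorem \ref{murphy})
We pass from $B$ to a configuration of points and lines, from there to a
diagram of modules, and finally to a representation. The first step is von
Staudt's construction, as in Mn\"ev's universality theorem \cite{Mnev}. We
give it in a form that works over any local ring.

Present $B$ by generators $z_1,\ldots,z_s$, the relation $z_1=1$, and
finitely many relations of the forms $z_az_b=z_c$ and $z_a+z_b=z_c$.
Include the relations $z_1z_a=z_a$ and $z_az_1=z_a$ for every $a$. Let
$w_a=\varphi(z_a)$. In the projective plane of $k^3$, consider the
coordinate points $[e_1],[e_2],[e_3]$ and the points
$$P_a^{ij}=[e_i-w_ae_j]$$
for $1\leq i<j\leq 3$. For each relation $z_a+z_b=z_c$, add the point
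$R=[e_1-w_ae_2-w_be_3]$. The following triples are collinear:
\begin{itemize}
\item $([e_i],[e_j],P_a^{ij})$, for all $a$ and all $i<j$;
\item $(P_a^{12},P_b^{23},P_c^{13})$, for each relation $z_az_b=z_c$;
\item $(P_a^{12},[e_3],R)$, $(P_b^{13},[e_2],R)$, and
$(R,P_1^{23},P_c^{13})$, for each relation $z_a+z_b=z_c$.
\end{itemize}
In every triple, the first two points are distinct. Our configuration
consists of these points and one line for each triple. Points or lines with
different labels are treated as different, even if they coincide. A lift of
the configuration is a lift of each point and line to a direct summand of
$A^3$, such that each line contains the three points of its triple.

A lift of $\varphi$ gives a lift of the configuration, by the same
formulas. Conversely, given a lift of the configuration, choose a basis
$e_1,e_2,e_3$ of $A^3$ that spans the lifted coordinate points and reduces
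to the standard basis. The lift of $P_a^{ij}$ is then $[e_i-w_a^{ij}e_j]$
for some lift $w_a^{ij}$ of $w_a$. Scale the basis so that
$w_1^{12}=w_1^{23}=1$. Each triple of the second kind says that
$w_a^{12}w_b^{23}=w_c^{13}$. From the relations $z_1z_a=z_a=z_az_1$, it
follows that $w_a^{ij}$ is an element $\wt{w}_a$ independent of $i$ and
$j$. So the $\wt{w}_a$ satisfy the multiplicative relations. For an
additive relation, the first two triples say that $R$ lifts to
$[e_1-\wt{w}_ae_2-\wt{w}_be_3]$, and then the third says that
$\wt{w}_a+\wt{w}_b=\wt{w}_c$. Thus $\varphi$ lifts.

Next, let $Q=k[X,Y]/(X,Y)^3$, and identify $k^3$ with the space
$\Sigma\subset Q$ of quadratic forms. Every subspace $W$ of $\Sigma$ is an
ideal in $Q$. Our diagram consists of the module $Q$ and the modules $Q/W$,
for $W$ a point, a line, or $\Sigma$ itself. Its arrows are the projections
$Q\to Q/W\to Q/\Sigma$, together with $Q/W\to Q/W'$ for each line $W'$ and
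each point $W$ of its triple.

A lift of the configuration gives a lift of the diagram, by quotients of
$A[X,Y]/(X,Y)^3$. Conversely, suppose that the modules and arrows lift. By
Nakayama's lemma, the lift $\wt{Q}$ of $Q$ is a quotient ring of $A[X,Y]$,
and the lifted arrows are surjective. Let $\wt{W}\subset\wt{Q}$ be the
kernel of the map to the lift of $Q/W$. This is a direct summand over $A$
which lifts $W$. It is also the annihilator of the lift of $Q/W$. So the
surjections show that $\wt{W}\subset\wt{\Sigma}$, and that
$\wt{W}\subset\wt{W}'$ for a point $W$ in the triple of a line $W'$. Since
$\wt{\Sigma}\cong A^3$, we have lifted the configuration.

It remains to find a representation that lifts exactly when the diagram
does. Let $M$ be the direct sum of the modules in the diagram. Let $H$ be
the finite group of automorphisms of the module $M\oplus M$ generated by
$$\begin{pmatrix}1&0\\1&1\end{pmatrix}\quad\text{and}\quad
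\begin{pmatrix}1&f\\0&1\end{pmatrix},$$
where $f$ runs over the identity of $M$, the projections to the summands,
and the arrows of the diagram.

Write $K$ as a finite extension of $F(x_1,\ldots,x_d)$, and extend the
lexicographic valuation in $x_1,x_2$ to $K$. Its value group is isomorphic
to $\Z^2$, and it is trivial on $F(z)$, where $z=x_3$. Let $\kappa$ be the
residue field. The image of $\Gamma_{\kappa}$ in $\Gamma_{F(z)}$ has some
finite index $e$. Every finite group is a Galois group over $F(z)$
\cite{Harbater}, and so there is a surjection $\Gamma_{F(z)}\to H^j$ with
$2^j>e$. Then $\Gamma_{\kappa}$ maps onto at least one of the factors. This
gives a homomorphism $\psi\colon\Gamma_{F(z)}\to H$ which is surjective on
$\Gamma_{\kappa}$. Let $\chi_1,\chi_2\colon\Gamma_K\to\Z_p$ be the Kummer
characters used in (\ref{product}), and let $\Gamma_K$ act on $M\oplus M$
by
\begin{equation}
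\label{formula}
\rho(\gamma)=(1+X)^{\chi_1(\gamma)}(1+Y)^{\chi_2(\gamma)}\psi(\gamma).
\end{equation}

Suppose that $\rho$ lifts to $A$. By Lemma \ref{tame}, we get a
representation of $\Z_p^2\times\Gamma_{\kappa}$ over $A$. The first factor
makes it a lift of the $k[X,Y]$-module $M\oplus M$. The second factor shows
that every element of $H$ lifts to an endomorphism of that module. In terms
of matrix units, it follows that $E_{21}$ and all the elements $fE_{12}$
lift, and hence so do $fE_{11}$ and $E_{22}$. By Lemma \ref{idempotent},
the diagram lifts.

Conversely, suppose that the diagram lifts, and let $\wt{M}$ be the
resulting lift of $M$. The generators of $H$ lift to automorphisms of the
module $\wt{M}\oplus\wt{M}$. These generate a profinite group $\wt{H}$ that
maps onto $H$. The group $\Gamma_{F(z)}$ has cohomological dimension 1 and
is therefore projective \cite[sections I.5.9 and II.3.3]{Serre}. So $\psi$
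lifts to $\wt{H}$, and then formula (\ref{formula}) defines a lift of
$\rho$.
\end{proof}

For the function field of a curve over $F$, every representation lifts, by
projectivity again.

\begin{question}
\label{surfaces}
Does every mod $p$ representation of $\Gamma_{\C(x,y)}$ have a continuous
lift to characteristic zero?
\end{question}

\section{The generic representation}

Theorem \ref{murphy} needs large dimensions for large $p$, because the
integer $p$ has to be written into the configuration. We now give
counterexamples of fixed dimension over an arbitrary base field. The
inertia group is used only to fix the shape of a lift. The obstruction
itself lies in the Galois cohomology of the residue field.

\begin{theorem}
\label{uniform}
Let $p$ be an odd prime, $F$ a field of characteristic not $p$, and
$n\geq 27$. Then no generic representation onto $GL_n(\F_p)$ over $F$ lifts
to characteristic zero.
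\end{theorem}

A lift over $F$ restricts to a lift over the algebraic closure of $F$. So
assume from now on that $F$ is algebraically closed, and that $p$ is odd.

Let $V$ be the $\F_p$-vector space with basis $e_1,\ldots,e_4$, and
consider the following quotient of its exterior algebra:
$$E=\Lambda(V)/(e_1e_2+e_3e_4)=\F_p\oplus V\oplus Z.$$
Here $Z$ has dimension 5, and there is nothing in degree 3. The 2-form
$e_1\wedge e_2+e_3\wedge e_4$ is not decomposable. Since $p$ is odd, that
gives:
\begin{equation}
\label{commute}
\text{two elements of $V$ that commute in $E$ are linearly dependent.}
\end{equation}
This remains true over any extension of $\F_p$.

Define a {\it deformation} of $E$ over $O$ to be an $O$-algebra $\wt{E}$,
free of finite rank, with an isomorphism $\wt{E}/\pi\cong E\otimes k_O$.
By Lemma \ref{rigid}, every deformation has a grading
$\wt{E}=O\oplus\wt{V}\oplus\wt{Z}$ that lifts the grading of $E$. Let $P$
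be the subgroup $1+V+Z$ of $E^*$, of order $p^9$. The next lemma adapts
Saltman's and Bogomolov's construction of unramified Brauer classes
\cite{Saltman, Bogomolov}: we construct such a class with coefficients in
$O$, where it has to vanish.

\begin{lemma}
\label{brauer}
Let $W$ be a faithful representation of $P$ over $F$, let $K=F(W)^P$, and
let $\psi\colon\Gamma_K\to P$ be the natural surjection. For every
deformation $\wt{E}$ of $E$, $\psi$ does not lift to a homomorphism
$\Gamma_K\to\wt{E}^*$.
\end{lemma}

\begin{proof}
Suppose that $\wt{\psi}$ is a lift. Its component in degree 0 is a
character, and after dividing by that character we have
$\wt{\psi}=1+x+z$, with $x$ in degree 1 and $z$ in degree 2. Then
$x\colon\Gamma_K\to\wt{V}$ is a homomorphism. Let $x_1,\ldots,x_4$ be its
coordinates in a basis that lifts $e_1,\ldots,e_4$, and let
$$\omega=x_1\cup x_2\in H^2(K,O/p^{10}).$$

Observe that (\ref{commute}) also holds in $\wt{E}$. Indeed, if two
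independent elements of $\wt{V}$ commute, then so do two elements that form
a basis for the saturation of their span, because $\wt{Z}$ is torsion-free.
Their reductions would contradict (\ref{commute}).

We claim that $\omega$ is unramified at every discrete valuation of $K$
over $F$. Let $L$ be the henselization and $\kappa$ the residue field. By
Lemma \ref{tame}, the restriction of $\wt{\psi}$ to $\Gamma_L$ factors
through $\Z_p\times\Gamma_{\kappa}$. Let $\tau$ be a generator of the first
factor. If $x(\tau)=0$, then the restriction of $\omega$ comes from
$\Gamma_{\kappa}$, and so its residue is zero. Suppose that
$x(\tau)\neq 0$. Since $\tau$ is central, $x(\tau)$ commutes with
$x(\gamma)$ for all $\gamma$ in $\Gamma_L$. So $x(\Gamma_L)$ lies in a
summand of $\wt{V}$ of rank 1. That is, on $\Gamma_L$, $x_1$ and $x_2$ are
multiples of a single homomorphism $y\colon\Gamma_L\to O$. As $p$ is odd,
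$y\cup y=0$, and so $\omega$ restricts to zero. The claim is proved.

Choose a basis for $O$ over $\Z_p$ and a primitive $p^{10}$th root of unity
in $F$. Then the components of $\omega$ are unramified elements of
$\Br(K)$ of $p$-power order. They become zero over $F(W)$, since they
remain unramified and that field is rational over $F$. Taking the transfer
back to $K$, we see that they are killed by $|P|=p^9$. The surjection
$\mu_{p^{10}}\to\mu_p$ induces multiplication by $p^9$ on Brauer groups.
Therefore $\omega$ is zero modulo $p$, and hence modulo $\pi$. Writing
$y_1,\ldots,y_4\colon P\to\F_p$ for the coordinates of the projection
$P\to V$, we conclude that $y_1\cup y_2$ is in the kernel of
$H^2(P,\F_p)\to H^2(K,\F_p)$.

This kernel is the group of negligible classes over $F$. For a finite group
$G$ and a finite $G$-module $M$, both of order invertible in $F$, the
negligible subgroup of $H^2(G,M)$ is generated by the images of the maps
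$$M^{G'}\otimes H^2(G',\Z)\to H^2(G',M)\to H^2(G,M),$$
given by product and transfer, for all subgroups $G'$ of $G$. That is a
theorem of Merkurjev and Scavia \cite[Theorem 1.3]{MS}, which Totaro
derives from the generation of twisted Chow groups by transfers
\cite[Theorem 8.1 and Corollary 8.3]{Totaro}. In our case, it shows that
$y_1\cup y_2$ comes from $H^2(P,\Z)$. So the image of $y_1\cup y_2$ in
$H^2(P,\Q/\Z)$ is zero, and the corresponding central extension of $P$ by
$\Q/\Z$ splits.

Let $g_i=1+e_i$. In $P$, we have
$$[g_1,g_2][g_3,g_4]=1+2(e_1e_2+e_3e_4)=1.$$
Commutators in a central extension do not depend on the choice of lifts.
So, by the splitting, the same relation holds for lifts of the $g_i$. On
the other hand, the extension is pulled back from the extension of $V$ with
commutator pairing $(y_1\wedge y_2)/p$. Computing there, we find that the
product of commutators is $\pm 1/p$ in $\Q/\Z$, a contradiction.
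\end{proof}

\begin{proof}
(Theorem \ref{uniform})
By Lemma \ref{generic}, it suffices to find one $n$-dimensional
representation over one extension of $F$ that does not lift. Let
$R=\F_p[X_0,\ldots,X_4]$, and write $J$ for the ideal generated by the
variables, over $\F_p$ or over $O$. Let $S=R/J$ and $Q=R/J^2$. Let
$M=E\oplus E$, with
$$X_j(u,u')=(0,ue_j),$$
where $e_0$ means 1. Then $J^2M=0$, and $M$ is generated by its first
summand. The $R$-module
$$D=M\oplus Q\oplus S^{\oplus n-26}$$
has dimension $20+6+(n-26)=n$. Let $H$ be its automorphism group. It
contains $P$, acting by left multiplication on both copies of $E$ and
trivially on the other summands. Let $W$ be a faithful representation of
$H$ over $F$, and let $\kappa=F(W)^H$. Then $\Z_p^5\times\Gamma_{\kappa}$
acts on $D$, the first factor by the operators $1+X_j$ and the second
through $H$. Using the Kummer characters of $t_0,\ldots,t_4$, we get a
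representation of the Galois group of $\kappa(t_0,\ldots,t_4)$.

Suppose that it lifts to $O$. By Lemma \ref{tame} and (\ref{product}), we
get a lift $\wt{D}$ of the module $D$, on which $\Gamma_{\kappa}$ acts by
module automorphisms. In particular, every element of $H$ lifts. For the
projection $\epsilon$ to any summand of $D$, $1-2\epsilon$ is in $H$. For
any homomorphism $f$ between two different summands, $1+f$ is in $H$. So
Lemma \ref{idempotent} decomposes $\wt{D}$ into lifts $\wt{M}$, $\wt{Q}$,
and $\wt{S}_i$ of the summands, and every homomorphism between different
summands lifts. Let us determine these modules in turn.

The modules $\wt{S}_i$ are all isomorphic, since the isomorphisms between
the copies of $S$ lift. Each $X_j$ acts on them by a scalar in $\pi O$.
Subtract that scalar from $X_j$ on all of $\wt{D}$. This changes neither
the reduction nor the endomorphisms, and now $J\wt{S}_i=0$.

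Let $u$ in $\wt{Q}$ be a lift of 1, so that $u,X_0u,\ldots,X_4u$ is a
basis. The homomorphisms $S\to Q$ lift. Taking linear combinations of their
images, we get elements $s_j=X_ju+c_ju$ killed by $J$, for some $c_j$ in
$O$. For $i\neq j$,
$$0=X_is_j-X_js_i=c_jX_iu-c_iX_ju.$$
So all the $c_j$ are zero, and $\wt{Q}\cong O[X_0,\ldots,X_4]/J^2$.

The homomorphisms $Q\to M$ lift, and so $\wt{M}$ is a quotient of a sum of
copies of $\wt{Q}$. Hence $J^2\wt{M}=0$. If $u_1,\ldots,u_{10}$ lift a
basis for the first copy of $E$, then the elements $u_i$ and $X_0u_i$ form
a basis for $\wt{M}$. It follows that the kernel and the image of $X_0$ are
both equal to $J\wt{M}$. So $N:=\wt{M}/J\wt{M}$ is free of rank 10, with
reduction $E\otimes k_O$, and $X_0$ maps it isomorphically to $J\wt{M}$.
For $1\leq j\leq 4$, define $T_j$ in $\End_O(N)$ by $X_j=X_0T_j$. Then
$T_j$ reduces to right multiplication by $e_j$.

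Let $\wt{E}$ be the algebra of endomorphisms of $N$ that commute with
$T_1,\ldots,T_4$. For an endomorphism $f$ of the module $\wt{D}$, the
component $\wt{M}\to\wt{M}$ of $f$ induces an element $\Phi(f)$ of
$\wt{E}$. To see that $\Phi$ is a ring homomorphism, it suffices to show
that every endomorphism of $\wt{M}$ which factors through $\wt{S}_i$ or
$\wt{Q}$ has image in $J\wt{M}$. For $\wt{S}_i$, the image is killed by
$X_0$, which is enough. For $\wt{Q}$, let $f\colon\wt{M}\to\wt{Q}$ be a
homomorphism, and write $c(w)$ for the constant term of $f(w)$. Given $w$
in $\wt{M}$, we have $X_1w=X_0w'$ for some $w'$, and so
$c(w)X_1=c(w')X_0$. Thus $c=0$. That is, $f$ maps into $J\wt{Q}$, and any
homomorphism back to $\wt{M}$ takes $J\wt{Q}$ into $J\wt{M}$.

Therefore $\Phi$ turns the action of $\Gamma_{\kappa}$ into a homomorphism
$\Gamma_{\kappa}\to\wt{E}^*$. Restrict it to the subgroup $\Gamma_K$, where
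$K=F(W)^P$. Modulo $\pi$, this is the action of $\Gamma_K$ on
$E\otimes k_O$ by left multiplication through $\psi$. Now $\wt{E}$ is a
saturated submodule of $\End_O(N)$. So $\wt{E}/\pi$ injects into the
algebra of operators that commute with right multiplication, which is
$E\otimes k_O$ acting on the left. The image contains $P$, and $P$ spans
$E$. Thus $\wt{E}$ is a deformation of $E$, and we have lifted $\psi$ to
$\wt{E}^*$. That contradicts Lemma \ref{brauer}.
\end{proof}

\begin{remark}
For $p=2$, Theorem \ref{murphy} and Lemma \ref{generic} show that the
generic representation onto $GL_n(\F_2)$ has no lift to characteristic zero
for some $n$, independent of $F$. So there is a single bound on the
dimension of a counterexample, for all primes $p$ and all base fields of
characteristic not $p$. We do not claim that 27 is optimal.
\end{remark}

\appendix

\section{Deformations of the algebra $E$}

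This appendix supplies the one fact about deformations that was used
above. The method is the usual analysis of overlapping quadratic relations,
as in Braverman--Gaitsgory \cite{BG}, with one extra step in degree 4. The
prime $p$ is odd.

\begin{lemma}
\label{rigid}
Every deformation $\wt{E}$ of $E$ over $O$ has an algebra grading
$\wt{E}=O\oplus\wt{V}\oplus\wt{Z}$, in degrees 0, 1, and 2, that lifts the
grading of $E\otimes k_O$.
\end{lemma}

\begin{proof}
In this proof, write $E$, $V$, and $Z$ for their extensions to $k_O$. The
kernel $I$ of the product $V\otimes V\to Z$ is spanned by the symmetric
tensors together with
$$r=\sum r_{ab}\,e_a\otimes e_b
=e_1\otimes e_2-e_2\otimes e_1+e_3\otimes e_4-e_4\otimes e_3.$$
Since $E$ is defined by these relations and vanishes in degree 3, we have
$V^{\otimes 3}=I\otimes V+V\otimes I$.

Let $\wt{V}$ be the span of any lifts of $e_1,\ldots,e_4$. The product map
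$\wt{V}\otimes\wt{V}\to\wt{E}/(O\oplus\wt{V})$ is a surjection of free
modules, and so its kernel $\wt{I}$ is a direct summand that lifts $I$. By
Nakayama's lemma,
\begin{equation}
\label{cubic}
\wt{V}^{\otimes 3}=\wt{I}\otimes\wt{V}+\wt{V}\otimes\wt{I}.
\end{equation}
On $\wt{I}$, the product has the form $\wt{\alpha}+\wt{\beta}$, for linear
maps $\wt{\alpha}\colon\wt{I}\to\wt{V}$ and $\wt{\beta}\colon\wt{I}\to O$
that are divisible by $\pi$. It suffices to choose $\wt{V}$ so that both
maps are zero. For then $\wt{Z}:=\wt{V}\cdot\wt{V}$ is a complement to
$O\oplus\wt{V}$, and all triple products vanish by (\ref{cubic}).

Suppose that $\wt{\alpha}$ and $\wt{\beta}$ are divisible by $\pi^j$, with
$j\geq 1$. We will make them divisible by $\pi^{j+1}$, by adding elements
of $\pi^jO$ to the basis of $\wt{V}$. Since $O$ is complete, that will
prove the lemma. Dividing by $\pi^j$ and reducing, we get maps
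$\alpha\colon I\to V$ and $\beta\colon I\to k_O$. By (\ref{cubic}), the
product $\wt{V}^{\otimes 3}\to\wt{E}$ is also divisible by $\pi^j$, and in
the same way it gives a map $\phi\colon V^{\otimes 3}\to E$. For $u$ in $I$
and $v,v_1,\ldots,v_4$ in $V$, associativity of $\wt{E}$ implies that
\begin{align*}
\phi(u\otimes v)&=(\alpha(u)+\beta(u))v,\\
\phi(v\otimes u)&=v(\alpha(u)+\beta(u)),\\
\phi(v_1\otimes v_2\otimes v_3)v_4&=v_1\phi(v_2\otimes v_3\otimes v_4).
\end{align*}
These identities persist over the algebraic closure of $k_O$.

Evaluating $\phi(v\otimes v\otimes v)$ in two ways shows that
$\alpha(v\otimes v)$ commutes with $v$. By (\ref{commute}), it is a
multiple of $v$. This holds for all $v$ over the algebraic closure, and so
$\alpha(v\otimes v)=2\lambda(v)v$ for a linear form $\lambda$ on $V$. Lift
$\lambda$ to $\wt{\lambda}\colon\wt{V}\to O$, and replace each $v$ in
$\wt{V}$ by $v-\pi^j\wt{\lambda}(v)$. This preserves the divisibility by
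$\pi^j$, and it subtracts $\lambda\otimes 1+1\otimes\lambda$ from $\alpha$.
So we can assume that $\alpha$ vanishes on symmetric tensors. We show that
$\alpha$ and $\beta$ are then zero.

Write $\{v,w\}=v\otimes w+w\otimes v$. For every $v$ in $V$, we have
$$r\otimes v+\sum r_{ab}\,\{v,e_a\}\otimes e_b
=v\otimes r+\sum r_{ab}\,e_a\otimes\{v,e_b\}.$$
Apply $\phi$ to both sides. The component in $Z$ says that $\alpha(r)$
commutes with every $v$. So $\alpha(r)=0$ by (\ref{commute}), and hence
$\alpha=0$. Since $(r_{ab})$ is skew-symmetric, the component in $V$ says
that
$$2\sum r_{ab}\,\beta(\{v,e_a\})e_b=0.$$
The matrix $(r_{ab})$ is invertible, and so $\beta$ vanishes on symmetric
tensors.

It follows that $\phi$ is alternating. Therefore
$\beta(r)e_3=\phi(r\otimes e_3)=2\phi(e_1\otimes e_2\otimes e_3)$.
Multiplying on the right by $e_2$ gives
$$\beta(r)e_3e_2=2e_1\phi(e_2\otimes e_3\otimes e_2)=0.$$
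Since $e_3e_2\neq 0$ in $E$, we have $\beta(r)=0$. Thus $\beta=0$, and the
induction is complete.
\end{proof}

\end{document}
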